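\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}{Problem}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\rt}{\mathsf{RT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{The Erd\H{o}s--Stone problem in Ramsey--Tur\'an theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
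The Ramsey--Tur\'an density $\varrho(H)$ is the largest asymptotic edge density of $H$-free graphs with sublinear independence number. Its value for cliques has been known since 1983. For general graphs there are two long-standing problems: (1) whether, as in the Erd\H{o}s--Stone--Simonovits theorem, every graph has the same density as some clique; (2) to determine the density of the octahedron $K_{2,2,2}$.

We answer the first question in the negative. For every $k\ge2$ we give a graph of density exactly $\frac{7k-13}{7k-6}$, which lies strictly between $\varrho(K_{2k-1})$ and $\varrho(K_{2k})$. We solve the second problem by showing that $\varrho(K_{2,2,2})=\varrho(K_4)=\frac14$, and we determine $\varrho(H)$ for all complete multipartite graphs and, more generally, all cographs. Both results rest on a new construction of Bollob\'as--Erd\H{o}s type.
\end{abstract}

\section{Introduction}

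By the theorem of Erd\H{o}s, Stone and Simonovits~\cite{ESim,EStone}, every graph has the same Tur\'an density as some clique. The graphs attaining these densities have independent sets of linear size. Ramsey--Tur\'an theory, which goes back to Erd\H{o}s and S\'os~\cite{ESos} and is surveyed in~\cite{SimSos}, asks what happens when such sets are forbidden as well. Let $\rt(n,H,m)$ be the maximum number of edges in an $H$-free graph $G$ on $n$ vertices with $\alpha(G)\le m$. The \emph{Ramsey--Tur\'an density} of $H$ is
\[
\varrho(H):=\lim_{\eps\to0}\limsup_{n\to\infty}\frac{\rt(n,H,\eps n)}{\binom n2}.
\]
This paper decides whether cliques still account for all densities in this setting.

\subsection{Background}

The work of Erd\H{o}s and S\'os~\cite{ESos}, Szemer\'edi~\cite{SzK4}, Bollob\'as and Erd\H{o}s~\cite{BE}, and Erd\H{o}s, Hajnal, S\'os and Szemer\'edi~\cite{EHSS} shows that for all $k\ge2$,
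\[
\varrho(K_{2k-1})=\frac{k-2}{k-1}\qquad\text{and}\qquad\varrho(K_{2k})=\frac{3k-5}{3k-2}.
\]
The last of these papers also introduced a substitute for the chromatic number. The \emph{modified arboricity} $a(H)$ is the least $q\ge3$ such that $V(H)$ can be partitioned into $\lfloor q/2\rfloor$ sets inducing forests and, if $q$ is odd, one further independent set. It is proved in~\cite{EHSS} that
\begin{equation}\label{eq:EHSS}
\varrho(H)\le\varrho(K_{a(H)}),\qquad\text{with equality if $a(H)$ is odd.}
\end{equation}
If $a(H)=2k$, then the join of $k-1$ graphs with large girth and small independence number is $H$-free, so
\begin{equation}\label{eq:gap}
\varrho(K_{2k-1})\le\varrho(H)\le\varrho(K_{2k}).
\end{equation}
An Erd\H{o}s--Stone theorem for Ramsey--Tur\'an densities would say that one of these two inequalities is always an equality. Balogh and Lenz~\cite[Section~4]{BL2} describe proving such a theorem as one of the major open problems of the area.

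\begin{problem}\label{prob:ES}
Is there, for every graph $H$, an integer $q$ with $\varrho(H)=\varrho(K_q)$?
\end{problem}

The standard test case is the octahedron $K_{2,2,2}$, for which~\eqref{eq:gap} gives $0\le\varrho(K_{2,2,2})\le\frac14$. The following question from~\cite{EHSS} is repeated, for instance, in~\cite{BL1,BL2,LRSS,SimSos}.

\begin{problem}\label{prob:oct}
Determine $\varrho(K_{2,2,2})$. In particular, is it zero?
\end{problem}

We solve both problems.

\subsection{Densities that belong to no clique}

Our first result answers Problem~\ref{prob:ES} negatively, with an exact value inside each of the intervals~\eqref{eq:gap}.

\begin{theorem}\label{thm:new}
For every $k\ge2$ there is a graph $H_k$ such that
\[
\varrho(K_{2k-1})<\varrho(H_k)=\frac{7k-13}{7k-6}<\varrho(K_{2k}).
\]
\end{theorem}

The graphs are explicit. The first one, $H_2$, has $42$ vertices and density $\frac18$.

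\subsection{The octahedron and complete multipartite graphs}

The original theorem of Erd\H{o}s and Stone concerns complete multipartite graphs. Our second result shows that in this form it does have a Ramsey--Tur\'an analogue. A \emph{cograph} is a graph that can be built from single vertices by taking disjoint unions and joins.

\begin{theorem}\label{thm:cograph}
Every cograph $H$ satisfies $\varrho(H)=\varrho(K_{a(H)})$. In particular $\varrho(K_{2,2,2})=\frac14$, that is,
\[
\rt(n,K_{2,2,2},o(n))=\frac{n^2}{8}+o(n^2).
\]
\end{theorem}

In a complete multipartite graph, a set induces a forest exactly when all but at most one of its vertices lie in one part. This gives the following formula, in which empty sums are zero.

\begin{corollary}
Let $1\le t_1\le\dots\le t_r$. Then $\varrho(K_{t_1,\dots,t_r})=\varrho(K_q)$, where $q\ge3$ is least such that $t_1+\dots+t_{r-\lceil q/2\rceil}\le\lfloor q/2\rfloor$.
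\end{corollary}

\subsection{Octahedron-free graphs of Bollob\'as--Erd\H{o}s type}

The lower bounds in both theorems come from one construction. Let $P$ be the six-vertex graph consisting of two paths $xzx'$ and $yy'y''$ together with the five edges
\[
xy,\quad xy',\quad x'y,\quad x'y',\quad zy''.
\]
For disjoint vertex sets $X,Y$, a \emph{copy of $P$ on $(X,Y)$} is a copy, not necessarily induced, with $x,z,x'\in X$ and $y,y',y''\in Y$. The order of $X$ and $Y$ matters.

\begin{theorem}\label{thm:construction}
Let $0<\delta\le\frac1{10}$ and let $n$ be sufficiently large. There are graphs $G'\subseteq G$ with vertex partition $X\cup Y$, where $|X|=|Y|=n$, such that the following hold.
\begin{enumerate}[label={\bfseries A\arabic*}]
\item\label{A1} $G[X]=G'[X]$ and $G[Y]=G'[Y]$, and these graphs have girth at least $5$ and independence number at most $4\delta n$.
\item\label{A2} $e_G(X,Y)\ge(\frac12-3\delta)n^2$ and $e_{G'}(X,Y)\ge(\frac14-2\delta)n^2$.
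\item\label{A3} $G$ contains neither $K_4$ nor $K_{2,2,2}$.
\item\label{A4} $G'$ contains no copy of $P$ on $(X,Y)$.
\end{enumerate}
\end{theorem}

Thus $G$ has the density of the Bollob\'as--Erd\H{o}s graph and avoids the octahedron as well as $K_4$. We will see that, when the independence number is sublinear, any cross density above $\frac14$ forces a copy of $P$. So $G'$ is also optimal, and this threshold is the source of the new values in Theorem~\ref{thm:new}.

\subsection{Related work}

The closest earlier construction is due to R\"odl~\cite{Rodl}. He blew up the Bollob\'as--Erd\H{o}s graph and sparsified its two sides, thereby excluding $K_{3,3,3}$ as well as $K_4$. We use the same sparsification on the side $Y$, and like~\cite{BE} we start from a Borsuk graph. The rhombus lemma of~\cite{BE} plays no role here. Our analysis of $Y$ assigns short lists of distinguished coordinates to a large independent set. This is in the spirit of the work of Dinur, Friedgut and Regev~\cite{DFR} and of Dinur, Mossel and Regev~\cite{DMR}, although we do not use their theorems.

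Much of the later work keeps the forbidden graph a clique and varies the rest of the problem; see, for example,~\cite{FLZ,GJLS,Sudakov}. For the variant in which every linear-sized set must contain a $K_p$, generalisations of the Bollob\'as--Erd\H{o}s graph were found by Balogh and Lenz~\cite{BL1,BL2} and by Liu, Reiher, Sharifzadeh and Staden~\cite{LRSS}. The latter paper was the starting point of this one. The value in Theorem~\ref{thm:new} equals the density that it finds for $K_{4k-2}$ when $p=4$, and our upper bound uses the weighted Tur\'an theorem proved there for that case.

\medskip
\noindent\textbf{Organisation.} Section~\ref{sec:tools} collects the tools. Theorem~\ref{thm:construction} is proved in Section~\ref{sec:construction}. In Section~\ref{sec:lower} we deduce Theorem~\ref{thm:cograph} and the lower bound in Theorem~\ref{thm:new}. The matching upper bound is in Section~\ref{sec:upper}, and Section~\ref{sec:remarks} lists some open questions.

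\medskip
\noindent\textbf{Notation.} We write $[N]=\{1,\dots,N\}$, and $|F|$ for the number of vertices of a graph $F$. For disjoint vertex sets $A,B$, let $d_G(A,B)=e_G(A,B)/(|A||B|)$. The notation $a\ll b$ means that $a>0$ is sufficiently small in terms of $b$ and all constants to its right.

\section{Properties of high dimensional cubes}\label{sec:tools}

We begin with two standard facts. The first follows from Erd\H{o}s's argument~\cite{Erdos} of deleting a vertex from each short cycle of a sparse random graph. The second is Gaussian concentration of measure (see~\cite{Ledoux}).

\begin{lemma}\label{lem:erdos}
For all $g,\gamma>0$ and all sufficiently large $n$, there is an $n$-vertex graph of girth greater than $g$ in which any two sets of at least $\gamma n$ vertices, not necessarily distinct or disjoint, are joined by an edge.
\end{lemma}

\begin{lemma}\label{lem:gauss}
In any dimension, two sets of standard Gaussian measure at least $\delta$ are at Euclidean distance at most $2\sqrt{2\log(1/\delta)}$.
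\end{lemma}

Let $d$ be odd and let $Q:=\{-1,1\}^d$, so that no two points of $Q$ are orthogonal. The \emph{Borsuk graph} $\cB$ has vertex set $Q$, and two points are adjacent if they agree in at most $d^{2/3}$ coordinates. An edge $uv$ of $\cB$ is \emph{special for} $w\in Q$ if $\ip{u,w}$ and $\ip{v,w}$ have the same sign.

Let $N\in\mathbb N$ and $\sigma\in(0,1)$. A \emph{bundle} is a tuple $\theta=(\theta_1,\dots,\theta_N)\in\Theta:=Q^N$, which we also view as an $N\times d$ matrix with rows $\theta_i$. Let $\nu$ be the following distribution on $\{-1,1\}^N$: with probability $1-\sigma$ choose one of the two constant vectors uniformly, and with probability $\sigma$ choose a uniformly random vector. Let $\mu$ be the distribution on $\Theta$ whose columns are independent with law $\nu$. So a random bundle consists of $N$ nearly parallel vectors, each of which is uniform on $Q$. For $u\in Q$ define
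\[
s_\theta(u):=\begin{cases}
1&\text{if }\ip{u,\theta_i}>0\text{ for all }i\in[N],\\
-1&\text{if }\ip{u,\theta_i}<0\text{ for all }i\in[N],\\
0&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:cube}
Let $\delta>0$ and $N\in\mathbb N$, and let $\sigma$ be sufficiently small. For every $\eps>0$ and every sufficiently large odd $d$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\alpha(\cB)\le\delta|Q|$.
\item For every $u\in Q$, we have $\mu(s_\theta(u)=1)=\mu(s_\theta(u)=-1)\ge(1-\delta)/2$.
\item For every $e\in E(\cB)$, we have $\mu(e\text{ is special for some }\theta_i)\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An independent set has Hamming diameter less than $d-d^{2/3}$. By Kleitman's theorem~\cite{Kleitman}, it is no larger than a Hamming ball of radius $\lceil(d-d^{2/3})/2\rceil$, which has size $o(2^d)$.

(ii) The two probabilities are equal by symmetry. For $i\ne1$, the pair $d^{-1/2}(\ip{u,\theta_1},\ip{u,\theta_i})$ has a law that does not depend on $u$. As $d\to\infty$, it converges to a pair of standard Gaussians with correlation $1-\sigma$. For small $\sigma$ and large $d$, the two signs therefore differ with probability at most $\delta/N$.

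(iii) Let $e=uv$. Write $\ip{u,\theta_i}=S_1+S_2$ and $\ip{v,\theta_i}=S_1-S_2$, where $S_1$ is the contribution of the coordinates in which $u$ and $v$ agree. Then $e$ is special for $\theta_i$ exactly when $|S_1|>|S_2|$. By Chebyshev's inequality and the central limit theorem, $|S_1|\le d^{2/5}<|S_2|$ with probability $1-o(1)$, uniformly in $e$.
\end{proof}

Define $\dist(\theta,\theta'):=|\{i:\theta_i\neq\theta'_i\}|$. For $U\subseteq\Theta$, let $U^+$ be the set of bundles at distance at most $1$ from $U$. The next lemma says that small sets of bundles expand, uniformly in the dimension.

\begin{lemma}\label{lem:expand}
For all $N\in\mathbb N$, $\sigma\in(0,1)$ and $K\ge1$ there is $\eps>0$, independent of $d$, such that every $U\subseteq\Theta$ with $\mu(U)\le\eps$ satisfies $\mu(U^+)\ge K\mu(U)$.
\end{lemma}

\begin{proof}
Suppose that $\mu(U^+)<K\mu(U)$. We bound $\mu(U)$ from below. An \emph{$i$-line} is a set of bundles obtained by fixing all rows except the $i$-th. Put $\kappa:=1/(NK)$. As long as some line $\Gamma$ meets the current set in a non-empty set of measure less than $\kappa\mu(\Gamma)$, delete this intersection, starting from $U$. Each line is used at most once, and for each $i$ the $i$-lines meeting $U$ are disjoint subsets of $U^+$. So the total measure deleted is at most $N\kappa\mu(U^+)<\mu(U)$, and a non-empty set $W\subseteq U$ remains.

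Let $E_i$ be the operator that averages over $i$-lines with respect to $\mu$. Then $E_i\mathbf 1_W\ge\kappa\mathbf 1_W$ for every $i$, whence
\begin{equation}\label{eq:lines}
E_1\cdots E_N\mathbf 1_W\ge\kappa^N\mathbf 1_W.
\end{equation}
As the columns are independent, $E_1\cdots E_N=M^{\otimes d}$, where $M$ is the Markov operator on $\{-1,1\}^N$ that resamples the $N$ entries in turn from their conditional distributions under $\nu$. It preserves $\nu$, and all its entries are positive because $\nu$ has full support. Hence, writing $\Pi$ for expectation with respect to $\nu$, there are $c=c(N,\sigma)\in(0,1)$ and a $\nu$-preserving Markov operator $M'$ with
\[
M=(1-c)M'+c\Pi=M'T,\qquad\text{where }T:=(1-c)I+c\Pi.
\]
The hypercontractivity theorem for finite product spaces~\cite[Chapter~10]{OD} gives $q=q(\nu,c)\in(1,2)$ such that $\|T^{\otimes d}h\|_2\le\|h\|_q$ for all $d$ and all $h\colon\Theta\to\mathbb R$. Since $(M')^{\otimes d}$ is a contraction on $L^2(\mu)$, it follows from~\eqref{eq:lines} that $\kappa^N\mu(W)^{1/2}\le\mu(W)^{1/q}$. Therefore $\mu(U)\ge\mu(W)\ge\kappa^{2qN/(2-q)}$.
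\end{proof}

\section{Octahedron-free graphs of Bollob\'as--Erd\H{o}s type}\label{sec:construction}

In this section we prove Theorem~\ref{thm:construction}. Here is an outline.

Every $y\in Y$ gives every $x\in X$ two signs $s$ and $f$, either of which may occasionally vanish. The sign $s$ comes from a bundle, and it alternates along an edge of $X$ unless that edge is special. The sign $f$ is random. It is constant along non-special edges and is drawn afresh across special ones. Along an edge of $Y$ we keep $s$ and reverse $f$.

For $Y$ to have small independence number, the reversal must be allowed some exceptions. The aim is to ensure that no two exceptions are joined by a short path of special edges. A large independent set in $Y$ would then yield a short list of special edges for each bundle, such that the lists of nearby bundles intersect. Lemma~\ref{lem:expand} rules this out. We use bundles rather than single vectors so that $f$ can be a majority vote over $N$ rows, which survives the replacement of a few of them.

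\subsection{Construction}

Given $\delta$, define
\[
m:=\lceil2\delta^{-4}\rceil,\qquad \ell:=m\lceil\delta^{-m}\log(1/\delta)\rceil,\qquad t:=\ell^2,\qquad r:=2(t+t^2+\dots+t^t),\qquad K:=r/\delta.
\]
Choose $N$ so large that
\begin{equation}\label{eq:N}
N>3r,\qquad \frac{2r}{\sqrt N}\le\delta,\qquad\frac{2r}{N}\le\frac{\delta^4}2,\qquad
\mathbb P\Bigl(\Bigl|\frac1{\sqrt N}\sum_{i=1}^N\sin\xi_i\Bigr|\le\delta\Bigr)\le2\delta,
\end{equation}
where the $\xi_i$ are independent standard Gaussians. The last inequality holds for large $N$ by the central limit theorem, as $\sin\xi_1$ has variance $(1-e^{-2})/2>2/5$. Next choose $\sigma$ as in Lemma~\ref{lem:cube}, then $\eps$ as in Lemma~\ref{lem:expand}, and finally $d$ as in Lemma~\ref{lem:cube}.

\medskip
\noindent\textbf{Step 1: the side $X$.}
By Lemma~\ref{lem:erdos} there is a graph $\Lambda$ of girth at least $5$ with $\alpha(\Lambda)\le\delta|\Lambda|/e(\cB)$. We define a graph $L$ of lamplighter type on
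\[
V(L):=Q\times V(\Lambda)^{E(\cB)}.
\]
Two vertices $(u,\omega)$ and $(v,\omega')$ are adjacent if $e:=uv$ is an edge of $\cB$, $\omega_e\omega'_e$ is an edge of $\Lambda$, and $\omega,\omega'$ agree in all other coordinates. We say that this edge \emph{lies over} $e$. For $x=(u,\omega)$ we write $\omega(x):=\omega$ and $s_\theta(x):=s_\theta(u)$.

The graph on $X$ is obtained from $\lceil n/|L|\rceil$ disjoint copies of $L$ by deleting vertices until $n$ remain. We regard every function on $V(L)$ as a function on $X$.

\medskip
\noindent\textbf{Step 2: states.}
Let $\cN$ be the finite set of partial maps from $E(\cB)$ to $V(\Lambda)$. For a bundle $\theta$, put
\[
\core(\theta):=\{e\in E(\cB): e\text{ is special for $\theta_i$ for all but at most $2r$ indices }i\}.
\]
For $x\in V(L)$ and $w\in Q$, define two elements of $\cN$:
\begin{itemize}
\item the \emph{label} $\lambda_w(x)$ is the restriction of $\omega(x)$ to the edges that are special for $w$;
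\item the \emph{cell} $c_\theta(x)$ is the restriction of $\omega(x)$ to $\core(\theta)$.
\end{itemize}
Now choose independently a bundle $\theta$ with law $\mu$, a standard Gaussian vector $\varphi\in\mathbb R^{[N]\times\cN}$, and a set $Z\subseteq\cN$ of \emph{erased} cells, containing each element independently with probability $\delta$. Define
\[
g_{\theta,\varphi}(x):=\frac1{\sqrt N}\sum_{i=1}^N\sin\varphi\bigl(i,\lambda_{\theta_i}(x)\bigr),
\qquad
f(x):=\begin{cases}\sgn g_{\theta,\varphi}(x)&\text{if }|g_{\theta,\varphi}(x)|>\delta\text{ and }c_\theta(x)\notin Z,\\0&\text{otherwise.}\end{cases}
\]
The pair $(\theta,f)$ is the \emph{state} of $(\theta,\varphi,Z)$. This defines a probability distribution on a finite set $\Sigma$ of states, which does not depend on $n$.

Two states $(\theta,f)$ and $(\theta',f')$, possibly equal, are \emph{compatible} if
\begin{enumerate}[label={\bfseries B\arabic*}]
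\item\label{B1} $\dist(\theta,\theta')\le r$, and
\item\label{B2} no two distinct vertices of $\{x\in V(L):f(x)=f'(x)\ne0\}$ are joined by a path of length $1$ or $2$ all of whose edges lie over edges of $\core(\theta)\cap\core(\theta')$.
\end{enumerate}

\noindent\textbf{Step 3: the side $Y$.}
Assign to the $n$ vertices of $Y$ states from $\Sigma$, so that a state of probability $p$ is used $(p+o(1))n$ times. Take a graph on $Y$ from Lemma~\ref{lem:erdos} with $g=4$ and $\gamma=\delta/(2|\Sigma|)$, and keep only the edges whose ends have compatible states.

\medskip
\noindent\textbf{Step 4: cross edges.}
For $x\in X$ and a vertex $y\in Y$ with state $(\theta,f)$, let
\[
xy\in E(G)\iff s_\theta(x)=f(x)\neq0,\qquad\qquad xy\in E(G')\iff s_\theta(x)=f(x)=1.
\]

\subsection{Structure of the side $X$}

The following lemma gives~\ref{A1} for $X$.

\begin{lemma}\label{lem:L}
\begin{enumerate}[label=\textup{(\roman*)}]
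\item If $x\ne x'$ are the ends of a path of length $1$ or $2$ in $L$, then $\omega(x)$ and $\omega(x')$ differ exactly at the edges of $\cB$ over which the path lies.
\item $L$ has girth at least $5$.
\item $\alpha(L)\le2\delta|L|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is immediate unless the path has two edges lying over the same $e$. In that case $x$ and $x'$ have the same first coordinate, and $\omega(x),\omega(x')$ agree outside $e$. As $x\ne x'$, they differ at $e$.

(ii) Consider a cycle of length at most $4$. Every coordinate of $\omega$ that changes along it changes at least twice. If the cycle lies over a single edge, then it is contained in a copy of the bipartite double cover of $\Lambda$, which has no such cycle. So it is a $4$-cycle lying twice over each of two edges $e\ne e'$. The cyclic order $e,e,e',e'$ contradicts~(i). In the order $e,e',e,e'$, the edge $e'$ joins two ends of $e$, which is also impossible.

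(iii) Let $I$ be independent, and put $I_u:=\{\omega:(u,\omega)\in I\}$. Let $e=uv\in E(\cB)$. If all coordinates other than $e$ are fixed, then the values of $\omega_e$ for which $\omega\in I_u\cap I_v$ form an independent set in $\Lambda$. Hence at most a $\delta/e(\cB)$ fraction of all $\omega$ lie in $I_u\cap I_v$. It follows that, for all but a $\delta$ fraction of the $\omega$, the set $\{u:\omega\in I_u\}$ is independent in $\cB$. Now apply Lemma~\ref{lem:cube}(i).
\end{proof}

\subsection{Independence number of the side $Y$}

We first show that short lists of core edges cannot be chosen in a stable way.

\begin{lemma}\label{lem:lists}
Let $\cA\subseteq\Theta$, and for each $\theta\in\cA$ let $D(\theta)\subseteq\core(\theta)$ have size at most $t$. Then every $\theta\in\cA$ outside a set of measure at most $\delta$ has the following property: for each $S\subseteq E(\cB)$ with $|S|\le t$, there is $\theta'\in\cA$ with $\dist(\theta,\theta')\le r$ and $D(\theta')\cap S=\varnothing$.
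\end{lemma}

\begin{proof}
For $\theta\in\Theta$ and integers $h,\rho\ge0$, let $\cH_h(\theta,\rho)$ be the family of all $S\subseteq E(\cB)$ with $|S|\le h$ that meet $D(\theta')$ for every $\theta'\in\cA$ with $\dist(\theta,\theta')\le\rho$. This family can only shrink as $\rho$ grows. Put $r_0:=0$ and $r_h:=r_{h-1}+2t^h$, so that $r_t=r$, and let
\[
\cA_h:=\{\theta\in\cA:\cH_h(\theta,r_h)=\varnothing\}.
\]
Then $\cA_0=\cA$, and $\cA_t$ is the set of bundles with the required property. Since $\sum_{h\le t}t^h/K\le\delta$, it suffices to prove that
\begin{equation}\label{eq:step}
\mu(\cA_{h-1}\setminus\cA_h)\le t^h/K\qquad\text{for all }h\in[t].
\end{equation}

\begin{claim}
If $\theta\in\cA_{h-1}$, then $|\cH_h(\theta,r_{h-1})|\le t^h$.
\end{claim}

\begin{poc}
For each set $S'$ of fewer than $h$ edges, fix a list $D(\theta')$ disjoint from $S'$ with $\theta'\in\cA$ and $\dist(\theta,\theta')\le r_{h-1}$. This is possible as $\theta\in\cA_{h-1}$. Any $S\in\cH_h(\theta,r_{h-1})$ meets all these lists. So $S$ can be built from the empty set in $h$ steps, each adding an element of the list fixed for the current set. Each step offers at most $t$ choices.
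\end{poc}

For $\rho\in\{r_{h-1}+1,r_{h-1}+3,\dots,r_h-1\}$ and a non-empty family $\cH$, define
\[
U(\rho,\cH):=\{\theta\in\cA_{h-1}:\cH_h(\theta,\rho-1)=\cH_h(\theta,\rho+1)=\cH\}.
\]
These sets cover $\cA_{h-1}\setminus\cA_h$. Indeed, for such a $\theta$, the $t^h+1$ families $\cH_h(\theta,r_{h-1}+2j)$ with $0\le j\le t^h$ are nested, non-empty and of size at most $t^h$, so two consecutive ones are equal.

Next, $\mu(U(\rho,\cH))\le\eps$. To see this, assume that $U(\rho,\cH)\ne\varnothing$. Then the members of $\cH$ are non-empty, and we fix $e\in S\in\cH$. For any $\theta\in U(\rho,\cH)\subseteq\cA_{h-1}$, the set $S\setminus\{e\}$ misses some list $D(\theta')$ with $\dist(\theta,\theta')\le r_{h-1}$, whereas $S$ meets this list. Thus $e\in\core(\theta')$, and so $e$ is special for at least $N-3r>0$ rows of $\theta$. The bound now follows from Lemma~\ref{lem:cube}(iii).

Finally, if $\tilde\theta$ is within distance $1$ of some $\theta\in U(\rho,\cH)$, then the triangle inequality gives
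\[
\cH=\cH_h(\theta,\rho+1)\subseteq\cH_h(\tilde\theta,\rho)\subseteq\cH_h(\theta,\rho-1)=\cH.
\]
So, for fixed $\rho$, the sets $U(\rho,\cH)^+$ are pairwise disjoint. Lemma~\ref{lem:expand} yields $\sum_\cH\mu(U(\rho,\cH))\le1/K$. Summing over the $t^h$ values of $\rho$ proves~\eqref{eq:step}.
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:key}
Every set $\Sigma'\subseteq\Sigma$ of probability at least $3\delta$ contains two compatible states, possibly equal.
\end{lemma}

\begin{proof}
Let $\cZ(\theta,\varphi)$ be the family of sets $Z$ for which the state of $(\theta,\varphi,Z)$ lies in $\Sigma'$. Let $\cA$ be the set of pairs $(\theta,\varphi)$ for which this family has probability at least $\delta$. Then $\cA$ has probability at least $2\delta$. The sets $T(\theta,\varphi)$ and $D(\theta,\varphi)$ below are chosen as functions of $\theta$ and $\cZ(\theta,\varphi)$. These take finitely many values, so all events that we consider are measurable.

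\medskip
\noindent\emph{Cells that cannot be erased.}
Let $(\theta,\varphi)\in\cA$. Call a set $S\subseteq\cN$ with $|S|\le m$ \emph{blocked} if it is contained in no member of $\cZ(\theta,\varphi)$. The empty set is not blocked. If there are $j$ pairwise disjoint blocked sets, then $\delta\le(1-\delta^m)^j$, so $j\le\delta^{-m}\log(1/\delta)$. Let $T(\theta,\varphi)$ be the union of a maximal family of pairwise disjoint blocked sets. Then $|T(\theta,\varphi)|\le\ell$, and
\begin{equation}\label{eq:erase}
\text{every $S\subseteq\cN\setminus T(\theta,\varphi)$ with $|S|\le m$ is contained in some $Z\in\cZ(\theta,\varphi)$.}
\end{equation}
Consider all pairs of members of $T(\theta,\varphi)$ that have domain $\core(\theta)$ and differ in one or two coordinates. Let $D(\theta,\varphi)\subseteq\core(\theta)$ be the set of coordinates in which some such pair differs. Then $|D(\theta,\varphi)|\le2\binom\ell2\le t$.

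\medskip
\noindent\emph{Choosing the bundles and the Gaussian vectors.}
Call $(\theta,\varphi)\in\cA$ \emph{flexible} if for every set $S$ of at most $t$ edges there is $\theta'$ with
\[
\dist(\theta,\theta')\le r,\qquad(\theta',\varphi)\in\cA,\qquad D(\theta',\varphi)\cap S=\varnothing.
\]
Applying Lemma~\ref{lem:lists} for each fixed $\varphi$ shows that the flexible pairs have probability at least $\delta$. So we can fix a bundle $\theta$ for which $\Phi:=\{\varphi:(\theta,\varphi)\text{ is flexible}\}$ has Gaussian measure at least $\delta$. As $2\sqrt{2\log(1/\delta)}<1/\delta$, Lemma~\ref{lem:gauss} applied to $\Phi$ and $-\Phi$ gives $\varphi,\varphi'\in\Phi$ with
\[
\|\varphi+\varphi'\|\le1/\delta.
\]
Since $(\theta,\varphi')$ is flexible, there is $\theta'$ with $\dist(\theta,\theta')\le r$, $(\theta',\varphi')\in\cA$ and
\begin{equation}\label{eq:disjoint}
D(\theta,\varphi)\cap D(\theta',\varphi')=\varnothing.
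\end{equation}
Let $R$ be the set of $x\in V(L)$ with $|g_{\theta,\varphi}(x)+g_{\theta',\varphi'}(x)|>2\delta$.

\begin{claim}
The sets of cells $c_\theta(R)$ and $c_{\theta'}(R)$ each have size at most $m$.
\end{claim}

\begin{poc}
Let $I:=\{i:\theta_i=\theta_i'\}$. For $x\in V(L)$, let $v_x\in\mathbb R^{[N]\times\cN}$ be $N^{-1/2}$ times the indicator vector of $\{(i,\lambda_{\theta_i}(x)):i\in I\}$, so that $\|v_x\|\le1$. Let $\psi$ be the coordinatewise absolute value of $\varphi+\varphi'$. Since $|\sin a+\sin b|\le\min\{2,|a+b|\}$, every $x\in R$ satisfies
\[
2\delta<\ip{v_x,\psi}+2r/\sqrt N,
\]
and hence $\ip{v_x,\psi}\ge\delta$ by~\eqref{eq:N}.

If $c_\theta(x)\neq c_\theta(x')$, then $\omega(x)$ and $\omega(x')$ differ at some $e\in\core(\theta)$. Thus $\lambda_{\theta_i}(x)\ne\lambda_{\theta_i}(x')$ whenever $e$ is special for $\theta_i$, and so $\ip{v_x,v_{x'}}\le2r/N\le\delta^4/2$. Consequently, if $x_1,\dots,x_j\in R$ have distinct cells with respect to $\theta$, then
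\[
\delta^2\le\Bigl\langle\frac1j\sum_{a=1}^jv_{x_a},\psi\Bigr\rangle^2\le\Bigl(\frac1j+\frac{\delta^4}2\Bigr)\frac1{\delta^2}.
\]
This gives $j\le2\delta^{-4}\le m$. The same argument applies to $\theta'$, which agrees with $\theta$ on $I$.
\end{poc}

\noindent\emph{Choosing the erased cells.}
By the claim and~\eqref{eq:erase}, there are $Z\in\cZ(\theta,\varphi)$ and $Z'\in\cZ(\theta',\varphi')$ with
\[
Z\supseteq c_\theta(R)\setminus T(\theta,\varphi)\qquad\text{and}\qquad Z'\supseteq c_{\theta'}(R)\setminus T(\theta',\varphi').
\]
Let $(\theta,f),(\theta',f')\in\Sigma'$ be the states of $(\theta,\varphi,Z)$ and $(\theta',\varphi',Z')$. They satisfy~\ref{B1}. If $f(x)=f'(x)\ne0$, then $x\in R$ and neither of its two cells is erased. Hence
\begin{equation}\label{eq:inT}
c_\theta(x)\in T(\theta,\varphi)\qquad\text{and}\qquad c_{\theta'}(x)\in T(\theta',\varphi').
\end{equation}
Suppose that two such vertices $x\ne x'$ are joined by a path as in~\ref{B2}, and let one edge of this path lie over $e$. By Lemma~\ref{lem:L}(i), the cells $c_\theta(x)$ and $c_\theta(x')$ differ at $e$ and in at most one other coordinate. So $e\in D(\theta,\varphi)$ by~\eqref{eq:inT}. In the same way $e\in D(\theta',\varphi')$, contradicting~\eqref{eq:disjoint}. Thus~\ref{B2} holds.
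\end{proof}

Now let $I\subseteq Y$ be independent, and let $\Sigma'$ be the set of states that occur at least $\delta n/(2|\Sigma|)$ times in $I$. By Step~3, no two states of $\Sigma'$, equal or not, are compatible. Lemma~\ref{lem:key} gives $|I|\le(3\delta+o(1))n+\delta n/2\le4\delta n$. The girth condition holds by construction, so~\ref{A1} is proved.

\subsection{Cross densities}

Fix $x\in V(L)$. Given $\theta$, the $N$ coordinates of $\varphi$ that occur in $g_{\theta,\varphi}(x)$ are distinct. By~\eqref{eq:N} and symmetry, $f(x)$ therefore takes each of the values $\pm1$ with conditional probability at least $(1-2\delta)(1-\delta)/2$. Together with Lemma~\ref{lem:cube}(ii), this shows that each of the events $s_\theta(x)=f(x)=1$ and $s_\theta(x)=f(x)=-1$ has probability at least
\[
\tfrac14(1-\delta)^2(1-2\delta)\ge\tfrac14-\delta.
\]
So every $x\in X$ has at least $(\frac12-2\delta-o(1))n$ neighbours in $Y$ in the graph $G$, and at least $(\frac14-\delta-o(1))n$ in the graph $G'$. This proves~\ref{A2}.

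\subsection{Forbidden subgraphs}

\begin{lemma}\label{lem:nopath}
Let $yy'$ be an edge of $G[Y]$. There is no path of length $1$ or $2$ in $G[X]$ all of whose vertices are adjacent to $y$ and both of whose ends are adjacent to $y'$.
\end{lemma}

\begin{proof}
Suppose that there is such a path, and let $(\theta,f)$ and $(\theta',f')$ be the states of $y$ and $y'$. Let $xz$ be an edge of the path, lying over $e$. Then $s_\theta(x)=f(x)\neq0$ and $s_\theta(z)=f(z)\ne0$.

If $s_\theta(x)\ne s_\theta(z)$, then $e$ is special for no row of $\theta$. In that case $x$ and $z$ have the same label for every row, so $g_{\theta,\varphi}(x)=g_{\theta,\varphi}(z)$ for all $\varphi$. This forces $f(x)=f(z)$, a contradiction. Hence $s_\theta(x)=s_\theta(z)$, and $e$ is special for every row of $\theta$. By~\ref{B1}, we get $e\in\core(\theta)\cap\core(\theta')$.

Let $x$ be an end of the path. Both $s_\theta(x)$ and $s_{\theta'}(x)$ are non-zero, and they are equal because the bundles share a row. So $f(x)=f'(x)\ne0$, and the path violates~\ref{B2}.
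\end{proof}

We now verify~\ref{A3}. Both sides are triangle-free, so a $K_4$ in $G$ would have two vertices on each side, contrary to Lemma~\ref{lem:nopath}. Suppose that $G$ contains an octahedron. Any four vertices of an octahedron contain a $4$-cycle, so by~\ref{A1} it has three vertices on each side, and these do not form a triangle. We can therefore name its parts $\{x,x'\}$, $\{z,z'\}$, $\{y,y'\}$ so that $x,x',z\in X$ and $y,y',z'\in Y$. Then the path $xzx'$ and the edge $yz'$ contradict Lemma~\ref{lem:nopath}.

To verify~\ref{A4}, suppose that $G'$ contains a copy of $P$ on $(X,Y)$. Let $(\theta,f)$, $(\theta',f')$ and $(\theta'',f'')$ be the states of $y$, $y'$ and $y''$. By the definition of $G'$, both $f$ and $f'$ equal $1$ at $x$ and at $x'$. Moreover,
\[
s_{\theta'}(x)=s_{\theta'}(x')=s_{\theta''}(z)=1.
\]
So the edges of $\cB$ over which $xz$ and $zx'$ lie are special for $\theta'_i$ whenever $\theta'_i=\theta''_i$. By~\ref{B1}, they are special for at least $N-r$ rows of $\theta'$, and hence for at least $N-2r$ rows of $\theta$. Thus the path $xzx'$ violates~\ref{B2} for the edge $yy'$. This completes the proof of Theorem~\ref{thm:construction}.\qed

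\section{Multipartite constructions}\label{sec:lower}

Let $k\ge2$ and let $H$ be the graph to be excluded. A \emph{$k$-extension} of $G$ or $G'$ is formed as follows. Put $V_1:=X$ and $V_2:=Y$. Add new classes $V_3,\dots,V_k$, each joined completely to all other classes and each spanning a graph from Lemma~\ref{lem:erdos} with $g=\max\{4,|H|\}$ and $\gamma=\delta$. The independence number of the extension is at most an $O(\delta)$ fraction of its order.

For $G$ we take class sizes in the ratio $2:2:3:\dots:3$, and for $G'$ in the ratio $4:4:7:\dots:7$. By~\ref{A2}, up to an error of $O(\delta)$, the edge densities are respectively at least
\begin{equation}\label{eq:densities}
1-\frac{8+4+9(k-2)}{(3k-2)^2}=\frac{3k-5}{3k-2}
\qquad\text{and}\qquad
1-\frac{32+24+49(k-2)}{(7k-6)^2}=\frac{7k-13}{7k-6}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:cograph}}

We use the following fact about cographs (compare~\cite{BBKNP}).

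\begin{lemma}\label{lem:cograph}
If a cograph contains neither $K_4$ nor $K_{2,2,2}$, then its vertex set can be partitioned into an independent set and a set inducing a forest.
\end{lemma}

\begin{proof}
We may assume that the cograph is connected and has at least two vertices, so that it is the join of non-empty cographs $F_1$ and $F_2$. As there is no $K_4$, one of them, say $F_1$, has no edges, and $F_2$ is triangle-free. Hence every component of $F_2$ is a single vertex or a complete bipartite graph. If $|F_1|=1$, then removing one colour class of $F_2$ leaves a star. If $|F_1|\ge2$, then $F_2$ has no $4$-cycle, so it is a forest.
\end{proof}

Let $H$ be a cograph. By~\eqref{eq:EHSS}, we may assume that $a(H)=2k$, and we need only prove the lower bound. Suppose that the $k$-extension of $G$ contains $H$. Each of $V_3,\dots,V_k$ induces a forest in $H$. By~\ref{A3}, the remaining vertices of $H$ induce a cograph without $K_4$ or $K_{2,2,2}$. By Lemma~\ref{lem:cograph}, $H$ splits into $k-1$ forests and an independent set, so $a(H)\le2k-1$. This contradiction shows that the extension is $H$-free. Letting $\delta\to0$ in~\eqref{eq:densities} gives $\varrho(H)\ge\varrho(K_{2k})$.\qed

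\subsection{The graphs $H_k$}

The graph $H_k$ has vertex classes $W_1,\dots,W_k$, defined as follows.
\begin{itemize}
\item For $i\in\{1,2\}$, the class $W_i$ is the disjoint union of sets $A_i$ and $B_i$, where $|A_i|=k+1$.
\item $B_1\cup B_2$ is the vertex set of $2k+2$ disjoint copies of $P$. Of these, $k+1$ are on $(B_1,B_2)$ and $k+1$ are on $(B_2,B_1)$.
\item For $i\ge3$, the class $W_i=:A_i$ is the vertex set of a matching with $k+1$ edges.
\item For every $i\in[k]$, the set $A_i$ is joined completely to $V(H_k)\setminus W_i$.
\end{itemize}
There are no other edges. Each $H_k[W_i]$ is a disjoint union of paths with at most three vertices, and contains $k+1$ disjoint edges.

\begin{lemma}\label{lem:lower}
The $k$-extension of $G'$ is $H_k$-free. Consequently, $\varrho(H_k)\ge\frac{7k-13}{7k-6}$.
\end{lemma}

\begin{proof}
Suppose that it contains $H_k$. For each $i$, some class $V_{\pi(i)}$ contains two vertices of $A_i$. As this class spans no $4$-cycle, it contains at most one vertex of $H_k$ outside $W_i$. It follows that $\pi$ is a permutation of $[k]$. It also follows that at most $k$ vertices of $H_k$ are \emph{misplaced}, where a vertex of $W_i$ is misplaced if it lies outside $V_{\pi(i)}$.

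Let $\pi(i)=1$ and $\pi(j)=2$. If $\{i,j\}=\{1,2\}$, then one of the $k+1$ disjoint copies of $P$ on $(B_i,B_j)$ has no misplaced vertex, contradicting~\ref{A4}. Otherwise $W_i$ and $W_j$ are joined completely. Each contains an edge without misplaced vertices, and these two edges span a $K_4$ in $G'$, contradicting~\ref{A3}. The bound on $\varrho(H_k)$ follows from~\eqref{eq:densities}.
\end{proof}

\section{Upper bounds}\label{sec:upper}

It remains to show that $\varrho(H_k)\le\frac{7k-13}{7k-6}$. We first prove that cross density above $\frac14$ forces $P$. We then follow the approach of~\cite{EHSS,LRSS} and reduce the problem to one about weighted graphs.

\subsection{The threshold for $P$}

We use two simple observations. The first follows from inclusion--exclusion, and the second from greedy colouring.
\begin{enumerate}[label={\bfseries C\arabic*}]
\item\label{C1} Let $0<\beta\le1$ and $M:=\lceil2/\beta\rceil$. Among any $M$ subsets of a finite set $\Omega$, each of size at least $\beta|\Omega|$, there are two with at least $|\Omega|/M^2$ common elements.
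\item\label{C2} A vertex set of a graph $F$ that induces a subgraph of maximum degree less than $\Delta$ has size at most $\Delta\alpha(F)$. In particular, any set of more than $2\alpha(F)$ vertices contains a path on three vertices.
\end{enumerate}

\begin{lemma}\label{lem:P}
Let $\gamma\ll\eta$. Let $A,B$ be disjoint non-empty vertex sets in a graph $F$ with $d_F(A,B)\ge\frac14+\eta$ and $\alpha(F)\le\gamma\min\{|A|,|B|\}$. Then $F$ contains a copy of $P$ on $(A,B)$.
\end{lemma}

\begin{proof}
Suppose not. Put $\beta:=\eta/10$ and $M:=\lceil2/\beta\rceil$. Call an edge inside $A$ or $B$ \emph{rich} if the common neighbourhood of its ends contains at least a $\beta$ fraction of the other set.

Every vertex lies in fewer than $M$ rich edges. Otherwise, by~\ref{C1}, some three-vertex path in one set is joined completely to an $M^{-2}$ fraction of the other set. By~\ref{C2}, this fraction contains another three-vertex path, and the two paths contain a copy of $P$ on $(A,B)$.

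Let $\mathcal M_B$ be a maximal matching of non-rich edges in $B$. By~\ref{C2}, it misses at most $M\alpha(F)\le\beta|B|$ vertices. Let $\tau$ be the involution that exchanges the ends of each of its edges. For $x\in A$, let $\Gamma(x)$ be the set of neighbours of $x$ covered by $\mathcal M_B$. Call an edge $xz$ inside $A$ \emph{skew} if $|\Gamma(x)\cap\tau\Gamma(z)|\ge\beta|B|$. This condition is symmetric in $x$ and $z$.

Every $z\in A$ lies in fewer than $M$ skew edges. Otherwise, by~\ref{C1}, it has distinct neighbours $x,x'\in A$ with
\[
|\Gamma(x)\cap\Gamma(x')\cap\tau\Gamma(z)|\ge|B|/M^2>2\alpha(F).
\]
By~\ref{C2}, this intersection contains an edge $yy'\notin\mathcal M_B$. Taking $y'':=\tau(y')$ completes a copy of $P$.

Let $\mathcal M_A$ be a maximal matching of edges in $A$ that are neither rich nor skew. It misses at most $2M\alpha(F)\le\beta|A|$ vertices. We count the pairs $(e,e')\in\mathcal M_A\times\mathcal M_B$ with at least two edges between $e$ and $e'$. Two such edges share an end in $B$, share an end in $A$, or are disjoint.
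\begin{itemize}
\item For each $e$, the first case occurs for at most $\beta|B|$ edges $e'$, since $e$ is not rich.
\item For each $e'$, the second case occurs for at most $\beta|A|$ edges $e$, since $e'$ is not rich.
\item For each $e$, the third case occurs for at most $\beta|B|$ edges $e'$, since $e$ is not skew.
\end{itemize}
So there are at most $\frac32\beta|A||B|$ such pairs, each contributing at most four edges. There are at most $\frac14|A||B|$ other pairs, each contributing at most one edge. Allowing for the unmatched vertices, we obtain $d_F(A,B)\le\frac14+6\beta+2\beta<\frac14+\eta$, a contradiction.
\end{proof}

\subsection{Reduction to weighted graphs}

Put $\rho_k:=\frac{7k-13}{7k-6}$, and choose $1/n\ll\eps\ll\zeta\ll\eta\ll1/k$. Let $F$ be an $n$-vertex graph with $\alpha(F)\le\eps n$ and $e(F)\ge(\rho_k+5\eta)n^2/2$. We must show that $H_k\subseteq F$.

Apply Szemer\'edi's regularity lemma~\cite{SzReg}. It partitions all but at most $\zeta n$ vertices into $m$ clusters of equal size, where $m\ge1/\zeta$ is bounded in terms of $\zeta$, so that all but at most $\zeta m^2$ pairs of clusters are $\zeta$-regular. Here a pair $(U,V)$ is $\zeta$-regular if $|d_F(U',V')-d_F(U,V)|\le\zeta$ for all $U'\subseteq U$ and $V'\subseteq V$ with $|U'|\ge\zeta|U|$ and $|V'|\ge\zeta|V|$. Give the irregular pairs weight $0$, and give a regular pair of density $d$ the weight
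\[
\begin{cases}
0&\text{if }d<\eta,\\
1&\text{if }\eta\le d<\frac14+\eta,\\
2&\text{if }\frac14+\eta\le d<\frac12+\eta,\\
4&\text{if }d\ge\frac12+\eta.
\end{cases}
\]

\begin{lemma}\label{lem:embed}
Let $J'\subseteq J$ be sets of clusters such that all pairs in $J$ have positive weight and all pairs in $J'$ have weight $4$. Then $H_k\subseteq F$ if either of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|J|+|J'|\ge2k$.
\item $|J|+|J'|\ge2k-2$, and some two clusters $U_1,U_2\in J\setminus J'$ form a pair of weight $2$ and are both joined with weight $4$ to every cluster of $J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~(i), assign to each of $W_1,\dots,W_k$ either one cluster of $J'$, or two clusters of $J\setminus J'$, one for each colour class of the forest $H_k[W_i]$. No cluster is to be assigned twice. This is possible because there is room for $\lfloor(|J|+|J'|)/2\rfloor$ classes. In case~(ii), assign $U_1$ and $U_2$ to $W_1$ and $W_2$, and treat $W_3,\dots,W_k$ as before, using the remaining clusters. At most $2k$ clusters are used.

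We embed $H_k$ in at most $|H_k|$ steps. For every cluster $U$ that is still needed, we keep a candidate set $C_U\subseteq U$ of unused vertices adjacent to all vertices embedded so far in other clusters. Each step will shrink these sets by a factor bounded in terms of $\eta$ and $k$. Hence $|C_U|\ge c|U|$ throughout, where $c=c(\eta,k)$ and $\zeta\ll c$. Call $x\in C_U$ \emph{typical} if it has at least $(d_F(U,V)-\zeta)|C_V|$ neighbours in every other candidate set $C_V$. By regularity, at least half of $C_U$ is typical.

First embed the classes that are split between two clusters, one typical vertex at a time. This is possible since all the densities are at least $\eta$.

Next embed the classes assigned to clusters of $J'$, one component at a time. Let $U\in J'$. Every other cluster $V$ that is still needed has $d_F(U,V)\ge\frac12+\eta$, so any two typical vertices of $C_U$ have at least $\eta|C_V|$ common neighbours in $C_V$. Put $M:=\lceil2\eta^{-2k}\rceil$. By~\ref{C2}, some typical $z\in C_U$ has $M$ typical neighbours $x\in C_U$. For each of them, the set
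\[
\prod_V\bigl(N_F(x)\cap N_F(z)\cap C_V\bigr)
\]
contains at least an $\eta^{2k}$ fraction of $\prod_VC_V$. By~\ref{C1}, there is a path $xzx'$ in $C_U$ whose vertices have at least $|C_V|/M^2$ common neighbours in every $C_V$. We embed the next component into this path.

This finishes case~(i). In case~(ii), embed $A_1$ into $U_1$ and $A_2$ into $U_2$, one typical vertex at a time. By regularity, the two remaining candidate sets have density at least $\frac14+\frac\eta2$, even after any $|H_k|$ vertices are removed. Repeated use of Lemma~\ref{lem:P} gives the $2k+2$ disjoint copies of $P$, with $k+1$ in each direction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:new}}

We need the following result of Liu, Reiher, Sharifzadeh and Staden. It is the case $p=4$, $t=k-1$ of~\cite[Lemma~5.13]{LRSS}, with their notion of a dominating extension written out.

\begin{lemma}[\cite{LRSS}]\label{lem:LRSS}
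Let $k\ge2$. Let the pairs of a non-empty finite set $S$ have weights in $\{0,1,2,3,4\}$, and suppose that every element has weighted degree greater than $4\rho_k|S|$. Then there are distinct $v_1,\dots,v_j\in S$ and $a_1,\dots,a_j\in\{1,2,3,4\}$ with $a_1+\dots+a_j\ge4k-2$ such that the following holds for every $i$. All pairs $v_hv_i$ with $h<i$ have weight at least $a_i$, and all but at most one of them have weight at least $5-4/a_i$.
\end{lemma}

For a set $S$ of clusters, let $w(S)$ be the total weight of its pairs. A regular pair of weight $w$ has density at most $w/4+\eta$. Only $O(\zeta n^2)$ edges of $F$ lie outside regular pairs, so the set of all clusters has weight at least $2(\rho_k+3\eta)m^2$. Choose $S$ to maximise
\[
w(S)-2(\rho_k+\eta)|S|(|S|+1).
\]
The maximum is positive, so $S\neq\varnothing$. Removing a cluster from $S$ does not increase this expression, so every cluster of $S$ has weighted degree at least $4(\rho_k+\eta)|S|$ within $S$.

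Apply Lemma~\ref{lem:LRSS} to $S$. Put $J:=\{v_1,\dots,v_j\}$ and $J_0:=\{v_i:a_i\ge2\}$. All pairs in $J$ have positive weight. Recall that no pair has weight $3$. So if $a_i\ge3$, then all pairs $v_hv_i$ with $h<i$ have weight $4$. If $a_i=2$, then the same holds with at most one exception, which has weight $2$. Hence the pairs of weight $2$ in $J_0$ form a forest on $J_0$, and all other pairs in $J_0$ have weight $4$.

Let this forest have $q$ components and $b$ edges, and put $c:=|J\setminus J_0|$. Then $|J|=q+b+c$. The later ends of the $b$ edges are distinct, and each has $a_i=2$. Therefore $4q+2b+c\ge4k-2$, which gives
\[
|J|+q=2q+b+c\ge2k-1+c/2.
\]

Suppose first that $b\ge1$. Let $U_1U_2$ be an edge of the forest, and let $J'$ contain one cluster from each of the other $q-1$ components. Then Lemma~\ref{lem:embed}(ii) applies.

Suppose now that $b=0$, and let $J':=J_0$. Then $|J|+|J'|=2q+c\ge2k$: this follows from the displayed inequality by integrality if $c\ge1$, and by parity if $c=0$. So Lemma~\ref{lem:embed}(i) applies.

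In both cases $H_k\subseteq F$. Since $\eta$ was arbitrarily small, $\varrho(H_k)\le\rho_k$, and Lemma~\ref{lem:lower} gives equality. Finally,
\[
\varrho(K_{2k-1})=1-\frac1{k-1}\;<\;\rho_k=1-\frac1{k-6/7}\;<\;1-\frac1{k-2/3}=\varrho(K_{2k}).
\]
This completes the proof of Theorem~\ref{thm:new}.\qed

\section{Concluding remarks}\label{sec-remarks}\label{sec:remarks}

We have shown that cliques account for the Ramsey--Tur\'an densities of all cographs, but not for those of all graphs. We do not determine $\varrho(H)$ for every $H$, and the following questions remain open.

\begin{itemize}
\item Each of $0$, $\frac18$ and $\frac14$ is the density of a graph with $a(H)=4$. For the value $0$, start with $K_{3,3}$ and add, for each of its vertices $v$, two new vertices adjacent to $v$ and to the three vertices opposite $v$. This graph splits into two forests, and deleting any independent set leaves a $4$-cycle. On the other hand, a graph $F$ of positive density contains $\Omega(n^6)$ copies of $K_{3,3}$. By~\ref{C2}, applied inside the common neighbourhoods of triples, all but $O(\alpha(F)n^5)$ of them extend to this graph.

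Are there any other Ramsey--Tur\'an densities in $[0,\frac14]$? We do not even know whether $0$ is an isolated value.

\item The constants in Section~\ref{sec:construction} depend very badly on $\delta$. For $K_4$, the independence number at which positive density becomes impossible is known fairly precisely~\cite{FLZ,Sudakov}. How small can the independence number of a dense octahedron-free graph be?

\item The same problem can be posed when every linear-sized set is required to contain a $K_p$, as in~\cite{BL1,BL2,LRSS}. It would be interesting to know whether combining our construction with the complex spheres of~\cite{LRSS} gives exact densities for graphs other than cliques when $p\ge3$.
\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{BL1} J. Balogh and J. Lenz, On the Ramsey--Tur\'an numbers of graphs and hypergraphs, \emph{Israel J. Math.} 194 (2013), 45--68.

\bibitem{BL2} J. Balogh and J. Lenz, Some exact Ramsey--Tur\'an numbers, \emph{Bull. Lond. Math. Soc.} 44 (2012), 1251--1258.

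\bibitem{BE} B. Bollob\'as and P. Erd\H{o}s, On a Ramsey--Tur\'an type problem, \emph{J. Combin. Theory Ser. B} 21 (1976), 166--168.

\bibitem{BBKNP} A. Brandst\"adt, S. Brito, S. Klein, L. T. Nogueira and F. Protti, Cycle transversals in perfect graphs and cographs, \emph{Theoret. Comput. Sci.} 469 (2013), 15--23.

\bibitem{DFR} I. Dinur, E. Friedgut and O. Regev, Independent sets in graph powers are almost contained in juntas, \emph{Geom. Funct. Anal.} 18 (2008), 77--97.

\bibitem{DMR} I. Dinur, E. Mossel and O. Regev, Conditional hardness for approximate coloring, \emph{SIAM J. Comput.} 39 (2009), 843--873.

\bibitem{Erdos} P. Erd\H{o}s, Graph theory and probability, \emph{Canad. J. Math.} 11 (1959), 34--38.

\bibitem{EHSS} P. Erd\H{o}s, A. Hajnal, V. T. S\'os and E. Szemer\'edi, More results on Ramsey--Tur\'an type problems, \emph{Combinatorica} 3 (1983), 69--81.

\bibitem{ESim} P. Erd\H{o}s and M. Simonovits, A limit theorem in graph theory, \emph{Studia Sci. Math. Hungar.} 1 (1966), 51--57.

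\bibitem{ESos} P. Erd\H{o}s and V. T. S\'os, Some remarks on Ramsey's and Tur\'an's theorem, \emph{Colloq. Math. Soc. J\'anos Bolyai} 4 (1970), 395--404.

\bibitem{EStone} P. Erd\H{o}s and A. H. Stone, On the structure of linear graphs, \emph{Bull. Amer. Math. Soc.} 52 (1946), 1087--1091.

\bibitem{FLZ} J. Fox, P.-S. Loh and Y. Zhao, The critical window for the classical Ramsey--Tur\'an problem, \emph{Combinatorica} 35 (2015), 435--476.

\bibitem{GJLS} J. Gao, S. Jiang, H. Liu and M. Sankar, Generalized Ramsey--Tur\'an density for cliques, arXiv:2403.12919.

\bibitem{Kleitman} D. J. Kleitman, On a combinatorial conjecture of Erd\H{o}s, \emph{J. Combin. Theory} 1 (1966), 209--214.

\bibitem{Ledoux} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

\bibitem{LRSS} H. Liu, C. Reiher, M. Sharifzadeh and K. Staden, Geometric constructions for Ramsey--Tur\'an theory, arXiv:2103.10423.

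\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Rodl} V. R\"odl, Note on a Ramsey--Tur\'an type problem, \emph{Graphs Combin.} 1 (1985), 291--293.

\bibitem{SimSos} M. Simonovits and V. T. S\'os, Ramsey--Tur\'an theory, \emph{Discrete Math.} 229 (2001), 293--340.

\bibitem{Sudakov} B. Sudakov, A few remarks on Ramsey--Tur\'an-type problems, \emph{J. Combin. Theory Ser. B} 88 (2003), 99--106.

\bibitem{SzK4} E. Szemer\'edi, On graphs containing no complete subgraph with $4$ vertices (in Hungarian), \emph{Mat. Lapok} 23 (1972), 113--116.

\bibitem{SzReg} E. Szemer\'edi, Regular partitions of graphs, in \emph{Probl\`emes combinatoires et th\'eorie des graphes}, CNRS, Paris, 1978, 399--401.

\end{thebibliography}

\end{document}
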